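\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Surv}{\mathrm{Surv}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The shape of an infection with recovery]{The Asymptotic Shape of an Infection with Recovery among Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an infection carried by a Poisson cloud of independent random walks on $\Zd$, $d\ge1$, in which infected particles recover at rate $\lambda$. For every $\lambda$ and every density above the critical one, we show that on the survival event the infected region grows linearly and has a deterministic asymptotic shape. Inside this shape, the infection agrees with the one started from all particles. The tools are regenerating points obtained by repeated trials, a coupled zone, and subadditivity.
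\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection*{Introduction}
Let a Poisson cloud of particles perform independent random walks on $\Zd$, and let an infection pass between particles that share a site. When infected particles never recover, Kesten and Sidoravicius proved that the infected region grows linearly \cite{KS05} and has an asymptotic shape \cite{KS08}. They then introduced recovery \cite{KS06}. The model becomes a contact process in a conservative medium, and one expects a shape theorem on the event that the infection survives. We know of no such theorem for any positive recovery rate, and even linear growth seems to be known only in perturbative regimes.

There are two obstacles. First, the infection may die, so hitting times are not integrable. Garet, Gou\'er\'e and Marchand \cite{GGM} face the same difficulty when they count open paths in oriented percolation. Their solution, built on the essential hitting times of \cite{GM}, has three steps: try repeatedly until a regenerating point is found, use subadditivity only along points with a long progeny, and reach all other points through the coupled zone. We follow this plan.

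Second, our medium has a long memory. It does not regenerate exactly, and the estimates on the coupled zone, which \cite{GGM} can quote from the theory of the contact process, are not available. Most of our work consists in supplying these two ingredients at every supercritical density.

\subsection*{The infection model}
Fix $d\ge1$ and $\lambda\ge0$. A \emph{particle} consists of a right-continuous trajectory $w:\R\to\Zd$ and a locally finite set of \emph{recovery marks} in $\R$. Let $\nu_x$ be the law of a two-sided simple random walk with jump rate $1$ and $w(0)=x$, with independent Poisson marks of intensity $\lambda$. Put $\nu=\sum_x\nu_x$. Under $\P_\rho$, the set $\eta$ of particles is a Poisson process with intensity $\rho\nu$. Its law is invariant under translations of $\Zd\times\R$, under lattice symmetries and, up to the convention at jump times, under time reversal.

A \emph{path} on $[s,t]$ is a function $\gamma:[s,t]\to\Zd$ for which there are times $s=t_0\le\dots\le t_q=t$ and particles $\zeta_1,\dots,\zeta_q$, its \emph{carriers}, such that on $[t_{i-1},t_i]$ the particle $\zeta_i$ follows $\gamma$ and has no mark. We then write $(\gamma(s),s)\to(\gamma(t),t)$. Paths can be cut and concatenated, and adding particles only adds paths. The \emph{infection} started from a set of space-time points is the set of points reached from it by paths. In other words, transmission is instantaneous, and a particle recovers at a mark unless another particle reinfects it on the spot. Set
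$$\xi_t=\{y:(0,0)\to(y,t)\},\qquad \overline\xi_t=\{y:\Zd\times\{0\}\to(y,t)\},\qquad H_t=\bigcup_{0\le s\le t}\xi_s,$$
$$\Surv=\{\forall t\ge0\quad\xi_t\ne\varnothing\},\qquad \rho_c(\lambda)=\inf\{\rho:\P_\rho(\Surv)>0\}.$$
Adding one infected particle at the origin, as in \cite{KS05}, gives a law that is absolutely continuous with respect to $\P_\rho$. Our results therefore also hold with that convention.

\subsection*{Shape theorem and previous results}
\begin{theorem}\label{T:main}
Let $d\ge1$, $\lambda\ge0$ and $\rho>\rho_c(\lambda)$. There is a norm on $\R^d$, with closed unit ball $U$, such that $\P_\rho$-almost surely on $\Surv$, for every $\epsilon\in(0,1)$ and all large $t$:
\begin{enumerate}
\item[a.] $H_t\subset(1+\epsilon)tU$;
\item[b.] every site of $(1-\epsilon)tU$ belongs to $\xi_s$ for some $s\in[t-\sqrt t,t]$;
\item[c.] $\xi_t\cap(1-\epsilon)tU=\overline\xi_t\cap(1-\epsilon)tU$.
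\end{enumerate}
\end{theorem}

Part b. has the following immediate consequence.

\begin{coro}\label{C:local}
If $\rho>\rho_c(\lambda)$, then almost surely on $\Surv$ every site is infected at arbitrarily large times. Thus local and global survival have the same critical density.
\end{coro}

Here is how this compares with earlier work.
\begin{itemize}
\item For $\lambda=0$, the shape theorem is due to Kesten and Sidoravicius \cite{KS08}. From their work we use as an input only the linear upper bound of \cite{KS05}.
\item In \cite{KS06} they prove a phase transition in $\lambda$, for the variant in which transmission occurs only at jump times.
\item Gracar and Stauffer \cite{GS} prove that, for $d\ge2$ and small $\lambda$, the infection spreads at positive speed with positive probability.
\item Baldasso and Stauffer \cite{BS} prove local survival for small $\lambda$, and survival for all $\lambda$ when the density is large. In particular $\rho_c(\lambda)$ is finite, and it tends to $0$ with $\lambda$.
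\end{itemize}

\subsection*{Open questions}
Our proof does not answer the following.
\begin{itemize}
\item Does the infection die out at $\rho=\rho_c(\lambda)$?
\item Does Theorem \ref{T:main} hold for the variant of \cite{KS06}? We use a symmetry under time reversal that this variant lacks.
\item Is there a shape theorem when healthy and infected particles jump at different rates? For $\lambda=0$, linear growth is proved in \cite{DS}.
\end{itemize}

\subsection*{Organization of the paper}
Section 2 collects preliminary results. The trees used there come from the renormalization of random interlacements (see \cite{Rath}), and the hierarchy of defects is in the spirit of \cite{Gacs}.

Section 3 builds the regenerating points. Every long path visits points around which the \emph{current} configuration is dense at all scales; a statement of this kind is at the heart of \cite{KS05}. From such a point, with a fixed positive probability, the infection contains a fresh copy of itself at a slightly lower density. Repeating this trial gives our substitute for essential hitting times. The coupling uses the soft local times of \cite{PT}, applied to independent walks as in \cite{HHSST}, and the loss of density plays the role of the sprinkling of \cite{GrM}.

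Section 4 shows by an entropy increment argument that a surviving infection spreads faster than diffusively. This allows us to run the steering construction of Bezuidenhout and Grimmett \cite{BG}. Section 5 derives the coupled zone.

Section 6 obtains directional limits by the method of Hammersley and Kesten for superconvolutive sequences \cite{Ham}, and Section 7 proves Theorem \ref{T:main}. The passage from half-spaces to exposed points in these two sections follows \cite{KS08}.

\subsection*{Notation}
We write $|\cdot|$ for the supremum norm on $\R^d$ or $\R^{d+1}$, $B(x,r)=\{y\in\Zd:|y-x|\le r\}$ and $B(r)=B(0,r)$. The kernel of the walk is $p_t(x,y)$. Constants $C,c>0$ may change from line to line, and $C_d$ depends only on $d$. An event holds \emph{with overwhelming probability} (w.o.p.) in $r$ if its probability is $1-O(r^{-K})$ for every $K$. We freely intersect polynomially many translates of such events.

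From now on we fix $\lambda$ and densities
$$\rho_c(\lambda)<\rho_0<\rho_1<\rho_2<\rho.$$

\section{Preliminary results}

\subsection{Speed and monotonicity}

\begin{lemm}\label{L:speed}
There is $\kappa\ge1$ such that, at every density at most $\rho$ and w.o.p.\ in $t$, every path that is defined on a subinterval of $[0,t]$ and starts or ends in $B(t)$ has diameter at most $\kappa t$.
\end{lemm}

\begin{proof}
Ignore the marks and add one infected particle at the origin. By \cite[Theorem 1]{KS05}, there is $C_1$ such that, for large $t$, the expected number of infected particles outside $B(C_1t)$ at time $t$ is at most $2e^{-t}$. A particle that leaves $B(C_1t+2t)$ before time $t$ is outside $B(C_1t)$ at time $t$ with probability at least $1/2$. So this infection leaves $B(C_1t+2t)$ before time $t$ with probability at most $4e^{-t}$.

A path starting in $B(t)$ lies in the infection without recovery started at time $0$ by its first carrier. W.o.p.\ all possible first carriers are in $B(3t)$ at time $0$, and we sum over them with Mecke's formula. Time reversal and monotonicity give the other cases.
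\end{proof}

We use without comment the elementary bound for single particles: for each $K$, w.o.p.\ in $t$, no particle that visits $B(t^K)$ during $[0,t]$ moves by more than $t^{3/5}$ during that interval.

The Harris--FKG inequality for Poisson processes \cite[Theorem 20.4]{LP} says that increasing events $A_1,\dots,A_q$ satisfy
\begin{equation}\label{E:FKG}
\textstyle\prod_i\P(A_i^c)\le\P\big(\bigcap_iA_i^c\big).
\end{equation}
Since spatial translations are ergodic, for every $\rho'>\rho_c(\lambda)$,
\begin{equation}\label{E:seed}
\lim_{m\to\infty}\P_{\rho'}(\text{the infection from }B(m)\times\{0\}\text{ dies out})=0.
\end{equation}

\subsection{Trees and sparse sets}
Put $\ell_k=2^{20k}(k!)^2$. In $\Z^{d+1}$, a \emph{$0$-tree} is a single point. A \emph{$(k+1)$-tree} is a set of diameter at most $\ell_{k+1}$ that is the union of two $k$-trees at distance at least $\ell_k$. Connectedness in $\Z^{d+1}$ refers to steps of norm $1$.

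\begin{lemm}\label{L:trees}
\begin{enumerate}
\item[a.] At most $C_0^{2^k}$ $k$-trees contain a given point, where $C_0=C_0(d)$.
\item[b.] A set of diameter $r\ge1$ contains at most $2r^{1/20}$ points of a tree.
\item[c.] If a connected set of diameter at least $\ell_k$ is the union of two sets, then one of them contains a $k$-tree.
\end{enumerate}
\end{lemm}

\begin{proof}
The number $N_k$ in a.\ satisfies $N_{k+1}\le(3\ell_{k+1})^{d+1}N_k^2$, and $\sum2^{-k}\log\ell_k<\infty$. For b., a set of diameter less than $\ell_j$ meets at most one $j$-subtree, which has $2^j$ points; take the least $j$ with $\ell_j>r$.

We prove c.\ by induction. A connected set of diameter at least $\ell_{k+1}$ containing a point $a$ crosses the annuli $\{2i\ell_k\le|\cdot-a|\le(2i+1)\ell_k\}$, $i=0,1,2$. Each crossing contains a $k$-tree lying in one of the two sets. Two of these three trees lie in the same set, and their union is a $(k+1)$-tree.
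\end{proof}

For $\Bad\subset\Z^{d+1}$, let $\Bad_j$ be the union of the $j$-trees contained in $\Bad$. A random set $\Bad$ is \emph{$\alpha$-sparse} if $\P(S\subset\Bad)\le\alpha^{|S|}$ for every subset $S$ of a tree. In that case $\P(a\in\Bad_j)\le(C_0\alpha)^{2^j}$. By the pigeonhole principle, a union of $q$ $\alpha$-sparse sets is $q\alpha^{1/q}$-sparse. We fix $\alpha_0=\alpha_0(d)>0$ such that
\begin{equation}\label{E:alpha}
\sum_{j\ge0}(3\ell_{j+1})^{d+1}(C_0\alpha_0)^{2^j}\le\frac1{20}.
\end{equation}
Let $k(r)$ be the largest $k$ with $\ell_k\le r^{1/4}$. Then $2^{k(r)}/\log r\to\infty$. So if $\Bad$ is $\alpha_0$-sparse, then w.o.p.\ in $r$ the set $\Bad_{k(r)}$ misses any given box of polynomial size.

Given $\Bad$ and $k\ge1$, call a point \emph{clean} if, for every $j<k$, its distance to $\Bad_j$ exceeds $\ell_{j+1}/20$. A \emph{route} is a sequence of points $(z_n,n)$ with $|z_{n+1}-z_n|\le1$.

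\begin{lemm}\label{L:geom}
\begin{enumerate}
\item[a.] Let $a_1,\dots,a_{\ell_k}$ be points at distance more than $\ell_k$ from $\Bad_k$, with $|a_i-a_j|=|i-j|$. Then one of them is clean.
\item[b.] Let $(z,n)$ and $(z',n')$ be clean, with $|z'-z|\le(n'-n)/2$. If the segment between them is at distance at least $2\ell_k$ from $\Bad_k$, then they are joined by a route that avoids $\Bad$.
\end{enumerate}
\end{lemm}

\begin{proof}
If $a\in\Bad_j\setminus\Bad_{j+1}$ and $b\in\Bad_j$, then
\begin{equation}\label{E:islands}
|a-b|\le3\ell_j\quad\text{or}\quad|a-b|>\ell_{j+1}/2.
\end{equation}
Indeed, otherwise two $j$-trees of $\Bad$ through $a$ and $b$ would form a $(j+1)$-tree.

a. Suppose that a stretch of $\lceil\ell_{j+1}/4\rceil$ consecutive points is at distance more than $\ell_{j+1}/20$ from $\Bad_{j+1}$. By \eqref{E:islands}, its $\ell_{j+1}/20$-neighbourhood meets $\Bad_j$ in a set of diameter at most $3\ell_j$. So either its first or its last $\lceil\ell_j/4\rceil$ points are at distance more than $\ell_{j+1}/20$ from $\Bad_j$. Iterate from $j=k-1$ down to $j=0$.

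b. We build $1$-Lipschitz functions $f_k,\dots,f_0:[n,n']\to\R^d$ with the right endpoints, such that the graph of $f_j$ is at distance at least $2\ell_j$ from $\Bad_j$. We take $f_k$ affine.

Given $f_{j+1}$, consider the points of $\Bad_j$ at distance less than $2\ell_j$ from its graph. None is in $\Bad_{j+1}$. Choose among them a maximal family with mutual distances greater than $3\ell_j$, hence greater than $\ell_{j+1}/2$. A chosen point $(z_0,t_0)$ satisfies
$$|f_{j+1}(t)-z_0|\le|t-t_0|+4\ell_j\quad\text{for all }t.$$
For each chosen point, add $20\ell_j(1-40|t-t_0|/\ell_{j+1})_+$ to the first coordinate of $f_{j+1}$. This defines $f_j$. By the last display, these tents have disjoint supports, and they vanish at the clean endpoints.

For $|t-t_0|\le5\ell_j$ we get $|f_j(t)-z_0|\ge10\ell_j$. So the new graph is at distance at least $2\ell_j$ from the points within $3\ell_j$ of $(z_0,t_0)$. The other points of $\Bad_j$ are far from the modified parts by \eqref{E:islands}, and at distance at least $2\ell_j$ from the unmodified parts by maximality. The slope increases by at most $800\ell_j/\ell_{j+1}$, and these numbers sum to less than $1/2$. Taking integer parts of $f_0$ at integer times gives the route.
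\end{proof}

\section{Regenerating points}\label{S:regen}

This section depends on two densities $\rho'<\rho''\le\rho$. We put $\epsilon=(\rho''-\rho')/5$. The \emph{cell} $(x,n)\in\Z^{d+1}$ is the set $\{x\}\times[n,n+1)$.

\subsection{Rich points}
Let $\Lambda_j=[-2^j,2^j)^d\cap\Zd$ and $m_j=2^{\lfloor j/4\rfloor}$. Let $\mathcal Q_j(x)$ be the partition of $x+\Lambda_{j+2}$ into cubes of side $m_j$. The integer $j_0$ below is fixed by Lemma \ref{L:poor}.

A point $(x,t)$ is \emph{$R$-rich}, for a given collection of particles, if for every $j\ge j_0$ with $2^j\le4R$, each cube of $\mathcal Q_j(x)$ holds at least $(\rho'+4\epsilon)m_j^d$ of these particles at time $t$. This depends only on the configuration at time $t$ in $B(x,16R)$.

A cell $(x,n)$ is \emph{$j$-poor} if, for some $Q\in\mathcal Q_j(x)$, fewer than $(\rho'+4\epsilon)m_j^d$ particles of $\eta$ satisfy
\begin{equation}\label{E:tame}
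w([n,n+1])\subset Q\quad\text{and}\quad|w(n-s)-w(n)|\le m_j+s^{3/5}\ \text{ for all }s\ge0.
\end{equation}
It is \emph{poor} if it is $j$-poor for some $j\ge j_0$. All points of a cell that is not poor are $R$-rich for every $R$.

Call $S\subset\Z^{d+1}$ \emph{thin} if every set of diameter $r\ge1$ contains at most $8r^{1/10}$ of its points. Subsets of trees are thin.

\begin{lemm}\label{L:poor}
One can choose $j_0$ so that, at every density at least $\rho''$ and for every finite thin set $S$,
$$\P(\text{all cells of }S\text{ are poor})\le\alpha_0^{|S|}.$$
\end{lemm}

\begin{proof}
By monotonicity we may work at density $\rho''$. Fix a large $j$, a thin set $S'$, and a cube $Q_a\in\mathcal Q_j(x_a)$ for each $a=(x_a,n_a)\in S'$. Let $f_a$ be $m_j^{-d}$ times the indicator of \eqref{E:tame} for $Q_a$ and $n_a$. As $j\to\infty$, $\int f_a\,d\nu\to1$.

We always have $\int f_af_b\,d\nu\le m_j^{-d}$. If $|a-b|\ge2^{j+4}$, the bound $p_t(x,y)\le C(t+|x-y|)^{-1/2}$ gives $\int f_af_b\,d\nu\le C|a-b|^{-1/2}$. As $S'$ is thin,
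$$\sum_{b\in S'}\int f_af_b\,d\nu\le C2^{j/10-j/4}+C\sum_{i\ge j}2^{i/10-i/2}\le C2^{-j/8}.$$
For $f\ge0$, the Laplace functional of $\eta$ shows that $F=\sum_{\zeta\in\eta}f(\zeta)$ satisfies
$$\P(F\le\E F-u)\le\exp\Big(-u^2\Big/2\rho''\!\int f^2d\nu\Big).$$
Apply this to $f=\sum_af_a$ and $u=\epsilon|S'|/2$, and sum over the at most $2^{(j+3)d|S'|}$ choices of cubes. For large $j$, all cells of $S'$ are $j$-poor with probability at most $\exp(-c2^{j/8}|S'|)$.

If all cells of $S$ are poor, then for some $j\ge j_0$ at least $|S|/j^2$ of them are $j$-poor. This has probability at most $\sum_{j\ge j_0}2^{|S|}\exp(-c2^{j/8}|S|/j^2)$, which is at most $\alpha_0^{|S|}$ for large $j_0$.
\end{proof}

\subsection{A fresh infection from a rich point}

\begin{lemm}\label{L:launch}
Let $m\ge1$ and $\delta>0$. There are $t_*,c_*>0$ such that the following holds for all large $R$. Start independent particles at time $0$ from a locally finite configuration for which $(0,0)$ is $R$-rich, and tag a particle located at $0$. There is an event of probability $c_*$, the \emph{tour}, which depends only on the tagged particle during $[0,t_*+1]$. There is also a coupling with a configuration $\eta'$ such that, given the tour, $\eta'$ has law $\P_{\rho'}$ and, with probability at least $1-\delta$:
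\begin{enumerate}
\item[(i)] if an $\eta'$-path starts in $B(m)\times\{t_*\}$, stays in $B(R)$ and ends at a time in $[t_*+1,R^{3/2}]$, then our particles carry a path from $(0,0)$ to its endpoint;
\item[(ii)] every particle of $\eta'$ that visits $B(R)$ during $[0,R^{3/2}]$ coincides with one of our particles from time $(4R)^{3/4}$ on.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $J\ge j_0$ be large, and let $j_1\ge J$ be the largest $j$ with $2^j\le4R$. Put $t_j=2^{3j/4}$ and $t_*=t_J$. Define
$$A_{J-1}=\varnothing,\quad A_J=\Lambda_{J+1},\quad A_j=\Lambda_{j+1}\setminus\Lambda_j\ \ (j>J),\quad A_j^+=A_{j-1}\cup A_j\cup A_{j+1}.$$
Independently, each untagged particle starting in $A_i$ receives class $i$ with probability $(\rho'+\epsilon)/(\rho'+3\epsilon)$, and each of the classes $i\pm1$ with probability $\epsilon/(\rho'+3\epsilon)$. Only the classes $J\le j\le j_1$ are used.

We recall the soft local time coupling \cite[Section 4]{PT}, \cite[Appendix A]{HHSST}. Finitely many independent random sites with laws $g_i$ can be built together with i.i.d.\ standard exponential variables $E_i$ and a Poisson process $\Pi$ of unit intensity on $\Zd\times\R_+$, so that the number of these sites equal to $z$ is $\Pi(\{z\}\times[0,G(z)])$, where $G=\sum_iE_ig_i$.

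Given the classes, apply this independently for each $j$ to the positions at time $t_j$ of the particles of class $j$. We get $\Pi_j$ and $G_j$. Put $h_j(z)=\sum_{x\in A_j}p_{t_j}(x,z)$. The points of $\Pi_j$ below $\rho'h_j$ are distributed as the positions at time $t_j$ of those particles of a cloud of density $\rho'$ that start in $A_j$. Give every point of $\Pi_j$ an independent future, with marks, to be followed by the particles that it represents. Complete the pasts independently, and add independent particles starting outside $\Lambda_{j_1+1}$. This defines $\eta'$, with law $\P_{\rho'}$ and independent of the tagged particle.

Let $z$ be within distance $2^{j-2}$ of $A_j$. The kernel $p_t(\cdot,z)$ is a product of unimodal laws on $\Z$ with maxima at most $Ct^{-1/2}$. Hence, over a partition of $\Zd$ into cubes $Q$ of side $m_j$,
$$\sum_Q\sum_{x\in Q}\Big(p_{t_j}(x,z)-\min_Qp_{t_j}(\cdot,z)\Big)\le Cm_jt_j^{-1/2}\le C2^{-j/8}.$$
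Each cube of $\mathcal Q_j(0)$ holds at least $(\rho'+3\epsilon)m_j^d$ untagged particles. So, for large $J$,
$$\E G_j(z)\ge\rho'h_j(z)+\epsilon\sum_{x\in A_j^+}p_{t_j}(x,z)-C2^{-j/8}\ge\rho'h_j(z)+\epsilon/2.$$
Now $G_j(z)$ is a sum of independent nonnegative terms, whose second moments add up to at most $Ct_j^{-1/2}\E G_j(z)$. The lower tail bound for such sums gives
$$\P\big(G_j(z)<\rho'h_j(z)\big)\le\exp(-c\sqrt{t_j}).$$

Therefore, if $J$ and then $R$ are large, the following events hold together with probability at least $1-\delta/2$.
\begin{itemize}
\item For $J\le j\le j_1$, we have $G_j\ge\rho'h_j$ within distance $2^{j-2}$ of $A_j$, and the particles of $\eta'$ from $A_j$ move by at most $2^{j-2}$ during $[0,t_j]$. They then coincide with some of ours from time $t_j$ on.
\item For $j>J$, the $\eta'$-paths from $B(m)\times\{t_*\}$ stay in $B(2^{j-1})$ until time $t_j$ (Lemma \ref{L:speed}). So they use no particle from $A_j$ before $t_j$.
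\item No particle of $\eta'$ starting outside $\Lambda_{j_1+1}\supset B(4R)$ visits $B(R)$ during $[0,R^{3/2}]$.
\end{itemize}
This gives (ii), and it shows that the $\eta'$-paths in (i) are paths of our particles.

Finally choose $h\in(0,1)$ so that, with probability at least $1-\delta/2$, no particle of $\eta'$ jumps from a site of $B(m)$ during $[t_*,t_*+h]$. The tour is the event that the tagged particle has no mark in $[0,t_*+1]$ and visits every site of $B(m)$ during $[t_*,t_*+h]$. It then meets every path as in (i).
\end{proof}

\subsection{Repeated trials}
Keep $m,\delta,t_*,c_*,R$ as above, fix $N$ with $(1-c_*)^N\le\delta$, and let $k\ge1$. Consider independent particles started from given positions, and an infection that they carry. Let $D$ be a finite set of cells. It may be random, provided that it is known at a stopping time preceding all its cells.

A \emph{trial} begins at the first time $\sigma$ at which some infected point $(x,\sigma)$ in a cell of $D$ is $R$-rich. We tag a particle at $x$. If it performs the tour, translated to $(x,\sigma)$, then $(x,\sigma)$ is the \emph{regenerating point} of $D$. Otherwise we begin a new trial as soon as possible from time $\sigma+t_*+1$ on, and so forth.

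A cell is infected if it contains an infected point. We say that $D$ is \emph{well infected} if it contains $N$ $k$-trees of infected cells whose projections on the time axis are at mutual distances at least $t_*+2$. By Lemma \ref{L:trees}, this holds if $D$ contains the cells visited by an infected path during a time $N(\ell_k+t_*+6)$. A set of cells is \emph{regular} if each of its $k$-trees has a cell all of whose points are $R$-rich.

\begin{lemm}\label{L:restart}
\begin{enumerate}
\item[a.] The probability that $D$ is well infected and regular, but has no regenerating point, is at most $\delta$.
\item[b.] For each $(x,\sigma)$, let $D'(x,\sigma)$ be a set of cells with times in $[\sigma+t_*+1,\sigma+R^{3/2}]$, which may depend on the past up to $\sigma$. Assume that under $\P_{\rho'}$, the paths from $B(x,m)\times\{\sigma+t_*\}$ that stay in $B(x,R)$ make it well infected with probability at least $1-2\delta$. Then the probability that $D$ has a regenerating point $(x,\sigma)$ and $D'(x,\sigma)$ is not well infected is at most $3\delta$.
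\end{enumerate}
\end{lemm}

\begin{proof}
In a., there are $N$ infected $R$-rich points at times at least $t_*+1$ apart, so at least $N$ trials fail. By the strong Markov property, each trial succeeds with conditional probability $c_*$.

For b., condition on the past at the beginning of the $i$-th trial and on the success of its tour. By Lemma \ref{L:launch}, $D'$ fails to be well infected with conditional probability at most $3\delta$. The events that the $i$-th trial is the successful one are disjoint, and we sum over $i$.
\end{proof}

\section{A block construction}

\subsection{Superdiffusive spreading}
The boxes of \cite{BG} have an uncontrolled height. We need a bound on it, so that particles do not travel between distant boxes and poor regions remain rare.

\begin{lemm}\label{L:spread}
Fix $m_0$. Let $\mathcal E_t$ be the event that the infection from $B(m_0)\times\{0\}$ is alive at time $t$ and has not left $B(t^{4/5})$ by then. Then $\P_{\rho_1}(\mathcal E_t)\to0$.
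\end{lemm}

\begin{proof}
Fix $\delta>0$. By \eqref{E:seed}, choose $m$ so that under $\P_{\rho_0}$ the infection from $B(m-1)$ dies out with probability at most $\delta^2$. Let $b=2^{40}$, let $n=b^p$ be the least power of $b$ above $t^{9/10}$, and let $\tau=\lfloor t/2n\rfloor$. We use Section \ref{S:regen} with $(\rho',\rho'')=(\rho_0,\rho_1)$, $R=2\kappa t$ and $k=k(\tau)$.

For $0\le i<n$, put $W_i=[2i\tau,(2i+1)\tau)$. Let $Y_i$ be the largest integer $h$ such that the set of cells in $\{x_1\ge h\}\times W_i$ is well infected. On $\mathcal E_t$, we have $|Y_i|\le t^{4/5}$ for large $t$. We claim that for large $t$ and all $i'<i<j$,
\begin{equation}\label{E:pattern}
\P_{\rho_1}(\mathcal E_t,\ Y_i\ge Y_{i'}\ge Y_j)\le5\delta.
\end{equation}

Let $D$ be the set of cells in $\{x\in B(t):x_1\ge Y_{i'}\}\times W_i$. It is known before $W_i$. It is regular w.o.p., by Lemma \ref{L:poor}, and it is well infected on the event in \eqref{E:pattern}. For $\sigma\in W_i$, let $D'(x,\sigma)$ be the set of cells in $\{y_1\ge x_1+1\}\times W_j$.

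Under $\P_{\rho_0}$, with probability at least $1-\delta^2$, some path from the box of radius $m-1$ centred at $x+(1,0,\dots,0)$, at time $\sigma+t_*$, crosses $W_j$. Take $2N$ subintervals of $W_j$ of length $\ell_k+2$, separated by gaps $t_*+4$. By Lemma \ref{L:trees} c., in each of them the path visits a $k$-tree contained in $\{y_1\ge x_1+1\}$ or in $\{y_1\le x_1+1\}$. So one of these two half-spaces is well infected during $W_j$. The two events are increasing and symmetric, so by \eqref{E:FKG} each has probability at least $1-\delta$. With Lemma \ref{L:speed}, the assumption of Lemma \ref{L:restart} b.\ holds. If $D$ has a regenerating point and $D'$ is well infected, then $Y_j>Y_{i'}$. So Lemma \ref{L:restart} gives \eqref{E:pattern}.

We now show that a sequence which rarely displays this pattern takes many values. Fix a realization in $\mathcal E_t$. Let $I$ be uniform on $\{0,\dots,n-1\}$, with digits $I_1,\dots,I_p$ in base $b$, the most significant first. Given $I_1,\dots,I_{q-1}$, let $\mu_a$ be the law of $Y_I$ conditioned on $I_q=a$. For $a<a'<a''$, put
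$$w_{aa'a''}=\sum_y\min\big(\mu_a(y),\mu_{a'}(y),\mu_{a''}(y)\big).$$
Independent samples $Y,Y',Y''$ from these three laws satisfy $Y'\ge Y\ge Y''$ with probability at least $w_{aa'a''}^3/6$. Thus \eqref{E:pattern} gives $\E[\mathbf1_{\mathcal E_t}w_{aa'a''}^3]\le30\delta$. Let $\beta_q$ be the average over $I_1,\dots,I_{q-1}$ of $\sum_{a<a'<a''}w_{aa'a''}$. Then
$$\E[\mathbf1_{\mathcal E_t}\beta_q]\le b^3(30\delta)^{1/3}.$$

The probability that $I_q$ is not one of its two most likely values, given $Y_I$ and the previous digits, is at most $\beta_q$. So its conditional entropy is at most $\log4+\beta_q\log b$. By the chain rule,
$$p\log b\le\log(2t^{4/5}+1)+p\log4+\log b\sum_q\beta_q.$$
For large $t$, the first two terms on the right are at most $0.9\,p\log b$ and $0.05\,p\log b$. Hence $p^{-1}\sum_q\beta_q\ge1/20$ on $\mathcal E_t$. Markov's inequality gives $\P_{\rho_1}(\mathcal E_t)\le20b^3(30\delta)^{1/3}$ for large $t$, and $\delta$ is arbitrary.
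\end{proof}

\subsection{Steering}

\begin{lemm}\label{L:steps}
Let $\delta\in(0,1/4)$. There is $m$ such that, for every large integer $L$, there is an integer $T\in[L/4\kappa,2L^{5/4}]$ with the following property. For all $e\in\{\pm1\}^d$, $i\le d$ and $0\le t\le T-1$, each of these two events has $\P_{\rho_1}$-probability at least $1-\delta$:
\begin{enumerate}
\item[(top)] a path in $B(L)$ goes from $B(m)\times\{0\}$ to a point $(x,t)$ with $e_jx_j\ge0$ for all $j$;
\item[(side)] a path in $B(L)$ goes from $B(m)\times\{0\}$ to a point $(x,t')$ with $t'\le T$, $e_ix_i=L$ and $e_jx_j\ge0$ for all $j$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $2\delta_1=\delta^{d2^d}$. Choose $m$ so that the infection from $B(m)$ dies out with probability at most $\delta_1^2$. Let $\mathrm{Top}(t)$ be the event that a path from $B(m)\times\{0\}$ stays in $B(L)$ until time $t$. Let $\mathrm{Side}(t)$ be the event that a path from $B(m)\times\{0\}$ reaches $\{|x|=L\}$ by time $t$. Survival implies one of the two, so by \eqref{E:FKG},
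$$\P_{\rho_1}(\mathrm{Top}(t)^c)\,\P_{\rho_1}(\mathrm{Side}(t)^c)\le\delta_1^2.$$
Let $T$ be the least integer with $\P_{\rho_1}(\mathrm{Side}(T)^c)\le2\delta_1$. Lemmas \ref{L:speed} and \ref{L:spread} give the bounds on $T$. For $t\le T-1$ we get $\P_{\rho_1}(\mathrm{Top}(t)^c)\le\delta_1/2$. Finally, $\mathrm{Top}(t)$ and $\mathrm{Side}(T)$ are unions of $2^d$ and $d2^d$ symmetric increasing events of the required form, and we apply \eqref{E:FKG} again.
\end{proof}

Take $\delta$ small, $m$ and $T$ from this lemma, and $L$ large. Use Section \ref{S:regen} with $(\rho',\rho'')=(\rho_1,\rho_2)$, $R=L$ and $k=k(L)$. Put
$$\Theta=(12d+2)T,\qquad M=\lceil\sqrt L\,\rceil.$$
We now call the points $(z,n)\in\Z^{d+1}$ \emph{blocks}. An infection \emph{occupies} $(z,n)$ if there is a path on $[n\Theta,n\Theta+M]$ that starts from an infected point, stays in $B(zL,3L)$, and whose carriers are all in $B(zL,4L)$ at time $n\Theta$.

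\begin{lemm}\label{L:steer}
Start independent particles from arbitrary positions at a time $t_0\ge(n-2)\Theta$, together with an infection. Let $D$ be a set of cells in $B(zL,3L)\times[t_0,(n-1)\Theta+T]$, and let $|z'-z|\le1$. For large $L$, the probability that $D$ is well infected, the set of cells in $B(zL,6L)\times[t_0,n\Theta]$ is regular, and $(z',n)$ is not occupied, is at most $C_d\delta$.
\end{lemm}

\begin{proof}
Take the regenerating point of $D$. Given a regenerating point $(x,\sigma)$, let $e\in\{\pm1\}^d$ point from $x$ towards $z'L$ in each coordinate, and put
$$V=\{x+v:\ v\in B(L),\ e_jv_j\ge-L^{2/3}\text{ for all }j\}.$$
We look for the next regenerating point in one of two sets of cells.
\begin{itemize}
\item A \emph{top step} uses the cells in $V\times(\sigma+t_*+[T/4-M,T/4])$.
\item A \emph{side step} in direction $i$ uses the cells in
$$\{y\in V:e_i(y_i-x_i)\ge L/2\}\times(\sigma+t_*+[1,T]).$$
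\end{itemize}
By Lemma \ref{L:speed}, w.o.p.\ the paths of Lemma \ref{L:steps} (with $t=T/4$ for the top) last longer than $M+1$, and spend their last $M$ units of time within $L^{2/3}$ of their endpoint. So both sets satisfy the assumption of Lemma \ref{L:restart} b. On the event of regularity, each step fails with probability at most $4\delta$.

Let $\Delta_j=|x_j-z'_jL|$. Initially $\Delta_j\le4L$. Any step replaces $\Delta_j$ by at most $\max(\Delta_j+L^{2/3},L)$. A side step in direction $i$ replaces $\Delta_i$ by at most $\max(\Delta_i-L/2,L)$.

Make six side steps in each direction. Each takes time at most $2T$, so afterwards $\sigma\le n\Theta-T$. Then make top steps, each of which takes a time between $T/5$ and $T/3$, until $\sigma>n\Theta-3T/4$. In all we make at most $C_d$ steps, and all the sets used lie above $B(zL,6L)$. At the end,
$$|x-z'L|\le2L\qquad\text{and}\qquad T/4+t_*\le n\Theta-\sigma\le3T/4.$$

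At this last regenerating point, apply Lemma \ref{L:launch} to the event (top) with $t=n\Theta+M-\sigma-t_*$. The resulting $\eta'$-path stays in $B(z'L,3L)$. W.o.p., its carriers during $[n\Theta,n\Theta+M]$ are in $B(z'L,4L)$ at time $n\Theta$. Since $T/4\ge(4L)^{3/4}$, they coincide with our particles by (ii), and the position of the path at time $n\Theta$ is infected by (i). So $(z',n)$ is occupied, except with a further probability $3\delta$.
\end{proof}

\subsection{Sparse defects}
Put $\alpha_1=(\alpha_0/4)^4$, so that a union of four $\alpha_1$-sparse sets is $\alpha_0$-sparse.

\begin{lemm}\label{L:blocks}
If $\delta$ is small and then $L$ is large, the following holds at every density in $[\rho_2,\rho]$. For the infection started from a finite set of sites at a given time, there is an $\alpha_1$-sparse set $\Bad$ of blocks such that, whenever $(z,n)\notin\Bad$ is occupied, so are all $(z',n+1)$ with $|z'-z|\le1$.
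\end{lemm}

\begin{proof}
Let $\mathcal R(z,n)$ be the set of cells in $B(zL,6L)\times[n\Theta,(n+1)\Theta]$. Let $\mathcal P(z,n)$ be the collection of particles located in $B(zL,24L)$ at time $n\Theta$. We take for $\Bad$ the union of two sets, and show that each is $\alpha$-sparse with $\alpha$ as small as we like.

Call $(z,n)$ \emph{irregular} if $\mathcal R(z,n)$ contains a $k$-tree of poor cells. Otherwise $\mathcal R(z,n)$ is regular for $\mathcal P(z,n)$: the particles counted in \eqref{E:tame} with $2^j\le4L$ have moved by at most $m_j+\Theta^{3/5}\le L$ since time $n\Theta$.

Let $S$ be a subset of a tree of blocks. Extract $S'\subset S$ with $|S'|\ge|S|/C_d$ and disjoint regions $\mathcal R$. A union of $k$-trees, one in each of these regions, is thin. Indeed, a set of diameter $r\ge1$ only meets regions whose blocks lie in a set of diameter at most $13r$, and we apply Lemma \ref{L:trees} b.\ twice. By Lemma \ref{L:poor}, all blocks of $S$ are irregular with probability at most
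$$\big(L^{C}(C_0\alpha_0)^{2^{k(L)}}\big)^{|S'|}.$$
The bracket tends to $0$ as $L\to\infty$.

Next consider the infection carried by $\mathcal P(z,n)$ alone, started from the sites infected at time $n\Theta$. Call $(z,n)$ \emph{unlucky} if it is occupied, $\mathcal R(z,n)$ is regular for $\mathcal P(z,n)$, and this local infection fails to occupy some $(z',n+1)$ with $|z'-z|\le1$. This event is determined by the past at time $n\Theta$ and by the behaviour of $\mathcal P(z,n)$ during $[n\Theta,(n+1)\Theta+M]$.

If $(z,n)$ is occupied, the local infection makes the cells in $B(zL,3L)\times[n\Theta,n\Theta+M]$ well infected. By Lemma \ref{L:steer}, $(z,n)$ is therefore unlucky with probability at most $C_d\delta$, given the past at time $n\Theta$. Given that past, blocks of level $n$ at mutual distances greater than $48$ are unlucky independently. Conditioning successively on every other level, we find that all blocks of a finite set $S$ are unlucky with probability at most $(C_d\delta)^{|S|/C_d}$.
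\end{proof}

We now fix $\delta$, $m$ and $L$, with $\delta$ small enough and $L$ large enough for the next lemma as well. We also ask that, at density $\rho$, the set
\begin{equation}\label{E:fast}
\{(z,0):\text{some particle has }w(0)\in B(zL,3L)\text{ and }|w(\Theta)-w(0)|>L\}
\end{equation}
be $\alpha_1$-sparse. This holds for large $L$, since $\Theta\le CL^{5/4}$ and these events are independent for blocks at distance greater than $6$.

\begin{lemm}\label{L:route}
Let $k'\ge1$. With $\P_{\rho_2}$-probability at least $3/4$, the infection from $B(x,m)\times\{u\}$ occupies all blocks of some route from level $n_0=\lceil u/\Theta\rceil+1$ to level $n_0+2\ell_{k'}$.
\end{lemm}

\begin{proof}
Choose $z$ with $|x-zL|\le L$. The event (top) makes the cells in $B(x,L)\times[u,u+T]$ well infected. By Lemmas \ref{L:poor} and \ref{L:steer}, $(z,n_0)$ is then occupied, and this happens with probability at least $9/10$. By \eqref{E:alpha}, with probability at least $9/10$, for all $j$ no point of $\Bad_j$ is within distance $\ell_{j+1}$ of $(z,n_0)$ or of $(z,n_0+2\ell_{k'})$. Lemma \ref{L:geom} b.\ then joins these blocks by a route avoiding $\Bad$, along which occupation propagates.
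\end{proof}

\section{The coupled zone}

From now on we work under $\P_\rho$. Given $r$, a point is a \emph{source} if a path of duration $r$ starts there, and a \emph{sink} if a path of duration $r$ ends there.

\begin{prop}\label{P:coupled}
There is $c_0>0$ such that, for every $K$ and w.o.p.\ in $r$, the following holds for all points $(x,s)$ and $(y,t)$ of $\Zd\times\R$ with norm at most $r^K$.
\begin{enumerate}
\item[a.] Some point of $B(x,r^2)\times\{s\}$ is both a source and a sink.
\item[b.] If $(x,s)$ is a source, $t-s\ge r^2$ and $|x-y|\le c_0(t-s)$, then $(x,s)\to(y,t')$ for some $t'\in[t,t+r]$.
\item[c.] If moreover $(y,t)$ is a sink, then $(x,s)\to(y,t)$.
\item[d.] If moreover $t-s\ge r^3$, the path in c.\ can be chosen within distance $r^3$ of the segment from $(x,s)$ to $(y,t)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Proof of a.} Let $s$ be an integer. Take $\lfloor\sqrt r\rfloor$ sites $x_i\in B(x,r^2/2)$ at mutual distances at least $30\kappa r$. Consider the events that a path of duration $2r+3$ starts at $(x_i,s-r-1)$ and has all its carriers in $B(x_i,10\kappa r)$ at that time. They are independent, and each has probability at least $\P_\rho(\Surv)-o(1)$. So w.o.p.\ one of them occurs. This gives a.\ for all times in $[s,s+1]$.

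\smallskip
For b.\ and c., we first take $c_0=L/4\Theta$ and fix $(x,s)$ and $(y,t)$ with integer times. We only assume paths of duration $r/2$ at these points. A union bound, Lemma \ref{L:speed} and a decrease of $c_0$ then give the general case. Put $k'=k(r)$.

\emph{A long path produces an occupied route.} Apply Section \ref{S:regen} with $(\rho',\rho'')=(\rho_2,\rho)$, with error $1/8$ in place of $\delta$, and with $R=C\ell_{k'}$ for a large constant $C$. Begin a trial whenever the infection from $(x,s)$ contains an $R$-rich point, leaving a time $\sqrt r$ between trials. Call the trial successful if a route of $\ell_{k'}$ occupied blocks appears during the next $\sqrt r$ units of time.

A trial succeeds with conditional probability at least $c_*/2$, with $c_*$ now the constant of this application of Lemma \ref{L:launch}. Indeed, given the tour, Lemma \ref{L:route} provides an occupied route for $\eta'$ with probability at least $3/4$. W.o.p.\ the paths involved stay within distance $R$ of the trial point. The second half of the route comes more than $(4R)^{3/4}$ after the start of the trial, so by (i) and (ii) our infection occupies it.

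W.o.p.\ no $k'$-tree of poor cells meets a given box of polynomial size. A path then visits an $R$-rich point in each time interval of length $\ell_{k'}+2$. If the infection lives for a time $r/2$, it makes at least $\sqrt r/5$ trials. So w.o.p., either it dies before that time, or it occupies a route of $\ell_{k'}$ blocks within distance $Cr$ of $(x/L,s/\Theta)$.

\emph{Clean blocks are occupied.} Let $n_*=\lfloor(s+t)/2\Theta\rfloor$. By time reversal, everything above applies to the backward infection, made of the points from which a path leads to $(y,t)$. For it, we let the block $(z,n)$ refer to the time $(n+1)\Theta$. Let $\Bad$ be the union of four sets: the sets of Lemma \ref{L:blocks} for the two infections, the set \eqref{E:fast} translated to level $n_*$, and its time reversal in the interval $[n_*\Theta,(n_*+1)\Theta]$. Then $\Bad$ is $\alpha_0$-sparse, so w.o.p.\ $\Bad_{k'}$ misses a box of polynomial size containing all that follows.

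By Lemma \ref{L:geom} a., the occupied route contains a clean block $(z_0,n_0)$. By Lemmas \ref{L:geom} b.\ and \ref{L:blocks}, every clean block $(z,n)$ of our box with $|z-z_0|\le(n-n_0)/2$ is occupied. The same holds backwards from $(y,t)$ if a path of duration $r/2$ ends there.

\emph{Proof of b.} Choose $z$ with $|y-zL|\le L$. The blocks $(z,n)$ with $n\Theta\in[t+1,t+r-1]$ lie in the forward cone above, and by Lemma \ref{L:geom} a.\ at least $\sqrt r$ of them are clean. So the infection meets $B(y,4L)$ at $\sqrt r$ or more of these times $n\Theta$. Whenever it does, with conditional probability at least $c$, a chosen infected particle visits $y$ within one unit of time and has no mark meanwhile. W.o.p.\ one of these attempts succeeds.

\emph{Proof of c.} Let $I=(n_*\Theta,(n_*+1)\Theta)$, and let $\mathcal H$ be generated by the trajectories and marks outside $I$. Call $z$ \emph{ready} if:
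\begin{itemize}
\item the forward infection at time $n_*\Theta$ and the backward infection at time $(n_*+1)\Theta$ both meet $B(zL,3L)$;
\item every particle that is in this box at one end of $I$ is within distance $L$ of that position at the other end.
\end{itemize}
This is an $\mathcal H$-measurable condition. Take $\lfloor r\rfloor$ consecutive blocks of level $n_*$, on a line parallel to the first axis and starting near $(x+y)/2L$. They lie in both cones, and each clean one is ready. By Lemma \ref{L:geom} a., there are $\sqrt r$ ready sites at mutual distances greater than $20$.

Given $\mathcal H$, the particles perform independent bridges during $I$, with independent marks. For each of these ready $z$, choose a particle on a forward infected site of the box at the beginning of $I$, and a particle on a backward infected site of the box at its end. All their endpoints are in $B(zL,4L)$. So with conditional probability at least $c$, they meet and have no mark in $I$, which gives $(x,s)\to(y,t)$. Distinct $z$ use distinct particles, so w.o.p.\ one of them succeeds.

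\emph{Proof of d.} Halve $c_0$. Cut $[s,t]$ into intervals with lengths between $r^{5/2}$ and $2r^{5/2}$. At each intermediate time, use a.\ to choose a point within $r^2+1$ of the segment that is both a source and a sink. Join consecutive points by c., and apply Lemma \ref{L:speed}.
\end{proof}

\section{Directional limits}

Fix $u\in\R^d$ with $\sum_i|u_i|=1$, and $e\in\{\pm1\}^d$ with $e\cdot u=1$. Put $g_n=n^{3/4}$. Let $X_n$ be the first time at which a path from $B(g_n)\times\{0\}$ that stays in $\{x\cdot u\ge-2g_n\}$ reaches $\{x\cdot u\ge n\}$, truncated at $3n/c_0$. Lemma \ref{L:speed} and Proposition \ref{P:coupled} a.\ and d., with $r=n^{1/5}$, show that w.o.p.
\begin{equation}\label{E:bounds}
n/2\kappa\le X_n\le2n/c_0.
\end{equation}
We say that a sequence of events holds \emph{summably} if the probabilities of the complements have a finite sum.

\begin{lemm}\label{L:dir}
There is $v(u)\in[c_0/2,2\kappa]$ such that, for every integer $n_0\ge1$ and every $\epsilon>0$, the event $|X_n-n/v(u)|\le\epsilon n$ holds summably along $n=2^kn_0$.
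\end{lemm}

\begin{proof}
Let $n/2\le n'\le2n$. We construct a copy $X'_{n'}$ of $X_{n'}$, independent of $X_n$, such that w.o.p.
\begin{equation}\label{E:subadd}
X_{n+n'}\le X_n+X'_{n'}+Cg_n.
\end{equation}

Split $\eta$ into $\eta^1$, the particles with $w(0)\cdot u\le n+g_n$, and $\eta^2$, the others. Let $\tilde\eta^1$ be an independent copy of $\eta^1$. Let $X$ be the variable $X_n$ computed in $\eta^1$, and $Z$ the endpoint of a path $\gamma_1$ that realizes it ($Z=0$ if there is none). W.o.p., no particle of $\eta^2$ enters $\{x\cdot u\le n+1\}\cap B(Cn)$ during $[0,Cn]$, so that $X=X_n$.

Let $X'$ be the variable $X_{n'}$ computed in $\tilde\eta^1\cup\eta^2$, with the origin of space-time moved to
$$\big(Z+\lceil6g_n\rceil e,\ X+10g_n/c_0\big).$$
It has the law of $X_{n'}$ and is independent of $\eta^1$. A path $\gamma_2$ that realizes it stays in $\{x\cdot u\ge n+2g_n\}$. So w.o.p.\ it has no carrier in $\tilde\eta^1$, and it is a path of $\eta$.

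Take $r=n^{1/5}$. The point of $\gamma_1$ at time $r$ before its end is a source, and the point of $\gamma_2$ at time $r$ after its start is a sink. Proposition \ref{P:coupled} d.\ joins them inside $\{x\cdot u\ge0\}$. The concatenation gives $X_{n+n'}\le X+X'+Cg_n$. Since $X=X_n$ w.o.p., a modification of $X'$ on an event of negligible probability gives \eqref{E:subadd}.

Taking expectations, we get $\E X_{n+n'}\le\E X_n+\E X_{n'}+C(n+n')^{3/4}$ whenever $n/2\le n'\le2n$. By \cite[Theorem 23]{dBE}, such an inequality implies that $a(n)=\E X_n/n$ converges. Call the limit $1/v(u)$; its bounds follow from \eqref{E:bounds}.

Put $b(n)=\E X_n^2/n^2$. Squaring \eqref{E:subadd} with $n'=n$ gives $b(2n)\le\frac12(b(n)+a(n)^2)+Cn^{-1/4}$, that is,
$$\tfrac12\operatorname{Var}(X_n/n)\le b(n)-b(2n)+Cn^{-1/4}.$$
So the variances are summable along $n=2^kn_0$, and Chebyshev's inequality concludes.
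\end{proof}

The coupled zone lets us pass from these crossings to arbitrary paths.

\begin{lemm}\label{L:upper}
Let $\epsilon>0$ and $A\ge1$. Summably along $t=2^k$, every path $\gamma$ on an interval $[s,s']$, with graph in $[-At,At]^{d+1}$, satisfies
$$(\gamma(s')-\gamma(s))\cdot u\le v(u)(s'-s)+\epsilon t.$$
\end{lemm}

\begin{proof}
Put $r=t^{1/5}$ and $h=2^{-p}t$, where $p$ is a large constant. Work on the events of Lemma \ref{L:speed} and Proposition \ref{P:coupled}. Suppose that $\gamma$ violates the inequality. After removing an initial piece, we may assume that $\gamma\cdot u$ is minimal at time $s$. The duration of $\gamma$ exceeds $r$, so $(\gamma(s+r),s+r)$ is a sink.

Choose $(z,\sigma)\in h\Z^{d+1}$ with $e_i(\gamma_i(s)-z_i)\in[h,2h)$ for all $i$, and $s-\sigma\in[3h/c_0,3h/c_0+h)$. By Proposition \ref{P:coupled} a.\ and d., a path from $B(z,r^2)\times\{\sigma\}$ reaches that sink inside $\{(x-z)\cdot u\ge-2r^3\}$. We continue it along $\gamma$.

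Let $n\in[\epsilon t/2,2At]$ be the largest multiple of $h$ not exceeding $(\gamma(s')-\gamma(s))\cdot u$. If $p$ is large, the variable $X_n$ translated to $(z,\sigma)$ is at most
$$s'-\sigma\le\frac{n+h-\epsilon t}{v(u)}+\frac{3h}{c_0}+h\le\frac{n-\epsilon t/2}{v(u)}.$$
The number of choices for $(z,\sigma,n)$ is bounded independently of $k$, and each $n$ has the form $2^{k-p}n_0$ with $n_0$ bounded. Lemma \ref{L:dir} concludes.
\end{proof}

\section{Proof of Theorem \ref{T:main}}

Define
$$U=\Big\{x\in\R^d:\ x\cdot u\le v(u)\text{ whenever }\textstyle\sum_i|u_i|=1\Big\}.$$
Since $c_0/2\le v\le2\kappa$ and $v$ is even, $U$ is the unit ball of a norm.

By compactness, finitely many of the half-spaces $\{x\cdot u\le v(u)+\epsilon'\}$, with $\epsilon'>0$ small, have their intersection inside $(1+\epsilon)U$. Part a.\ therefore follows from Lemmas \ref{L:speed} and \ref{L:upper} and the Borel--Cantelli lemma.

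Recall that $w\in U$ is \emph{exposed} if it is the only maximizer on $U$ of $x\mapsto x\cdot u$ for some direction $u=u_w$.

\begin{lemm}\label{L:legs}
Let $w$ be exposed, $n_0\ge1$ and $\epsilon>0$. Summably along $n=2^kn_0$, some path goes from $B(g_n)\times\{0\}$ to a point within distance $\epsilon n$ of $\frac n{v(u_w)}(w,1)$.
\end{lemm}

\begin{proof}
Write $u=u_w$, and let $Z$ be the endpoint of a path realizing $X_n$. Fix $\epsilon'>0$ and a finite set $F$ of directions. By Lemmas \ref{L:speed}, \ref{L:dir} and \ref{L:upper}, summably, $|X_n-n/v(u)|\le\epsilon'n$ and $v(u)Z/n$ lies in the compact set
$$\{x:\ |x|\le C,\ x\cdot u\ge v(u),\ x\cdot u'\le v(u')+\epsilon'\text{ for all }u'\in F\}.$$
The intersection of these sets over all $F$ and $\epsilon'$ is contained in $U\cap\{x\cdot u\ge v(u)\}$, hence in $\{w\}$. So one of them lies in any prescribed neighbourhood of $w$.
\end{proof}

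We now prove b.\ and c. The set $U$ is the closed convex hull of its exposed points \cite[Section 18]{Rock}. So there is a finite set $W$ of exposed points whose convex hull contains $(1-\epsilon/2)U$.

Let $t=2^k$, $r=t^{1/5}$ and $h=2^{-p}t$, with $p$ a large constant. By the Borel--Cantelli lemma, almost surely for all large $k$, the conclusions of Lemma \ref{L:speed} and Proposition \ref{P:coupled} hold, together with the following. For every $w\in W$, every positive multiple $n\le Ct$ of $h$, and every point of $h\Z^{d+1}$ with norm at most $Ct$, the translate to this point of the event of Lemma \ref{L:legs} occurs, with error at most $h$. We call the corresponding path a \emph{leg}.

Let $t'\in[t/2,t]$ and $y\in(1-\epsilon)t'U\cap\Zd$. Write
$$y=\sum_{w\in W}s_ww,\qquad s_w\ge0,\qquad\sum_ws_w\le(1-\epsilon/2)t'.$$
For each $w$, choose a positive multiple $n_w$ of $h$ with $|n_w/v(u_w)-s_w|\le Ch$. Place the corresponding legs one after another. Each is based at a point of $h\Z^{d+1}$ that lies within distance $h$ in space of the end of the previous leg, and between $4h/c_0$ and $4h/c_0+h$ later in time. For the first leg, $(0,0)$ plays the role of the previous end.

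On $\Surv$, the point $(0,0)$ is a source. On each leg, the point at time $r$ after the start is a sink, and the point at time $r$ before the end is a source. So Proposition \ref{P:coupled} c.\ links $(0,0)$ to the first leg, and each leg to the next.

The last leg ends within distance $C|W|h$ of $y$, at a time at most $(1-\epsilon/2)t'+C|W|h$. If $p$ is large, both $(y,t'-r)$ and $(y,t')$ lie in the cone of Proposition \ref{P:coupled} issued from its source. By part b.\ of that proposition, $y$ is infected at some time in $[t'-r,t']\subset[t'-\sqrt{t'},t']$. If $y\in\overline\xi_{t'}$, then $(y,t')$ is a sink, and part c.\ gives $y\in\xi_{t'}$. The inclusion $\xi_{t'}\subset\overline\xi_{t'}$ always holds. Letting $\epsilon$ run over the rationals proves the theorem. \qed

\end{document}
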